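# Sampling arbitrary Gaussian mixtures in polynomial time from a density oracle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Known polynomial-time guarantees for sampling a high-dimensional mixture with unknown, well-separated modes from its unnormalized density require the components to have the same shape. We remove this requirement. Any mixture of $k$ Gaussians in $\mathbb R^d$, with means of norm at most $D$ and covariances between $I$ and $\kappa I$, can be sampled to total variation error $\varepsilon$ in time $\mathrm{poly}(d,k,D,\kappa,\log(1/\varepsilon))$. No separation or minimum weight is assumed. This follows from a general reduction: an oracle for a mixture of components $e^{-V_j}$, with polynomial potentials $V_j$, can be converted into oracles for the components, in time polynomial also in the degree. In particular, mixtures of log-concave components with polynomial potentials of different shapes can be sampled in polynomial time. The algorithm reads polynomially many bits of each oracle value, and we show that this is necessary.

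## 1. Introduction

We want to sample from $\pi\propto e^{-f}$, where $\pi$ is a mixture with unknown components and we can only evaluate $f$.

### Previous results

- Ge, Lee and Risteski [1] showed that simulated tempering samples mixtures of *translates* of one smooth, strongly log-concave density. Their time bound is polynomial in the dimension $d$, the displacement $D$ of the modes, the smoothness and convexity parameters, $1/\varepsilon$, and the inverse minimum weight $1/w_{\min}$.
- Garg, Balasubramanian and Zhou [2] obtained polylogarithmic dependence on $1/\varepsilon$ for Gaussians with a *shared covariance*, at a cost exponential in $d$.
- Zhou [3] proved the best bound we know for translates: mixing time $O(d^2\log^2D\,\log(1/\varepsilon))$ when the other parameters, including $w_{\min}$, are fixed.

Unequal covariances are the standard obstacle. Tempering can then mix exponentially slowly for every temperature ladder [4]. Ge, Lee and Risteski proved an exponential query lower bound for *perturbed* mixtures of two Gaussians whose variances differ by a constant factor. Positive results for unequal covariances require fixed dimension [5], further conditions on the mixture [6], or an idealized transition kernel [7]. To our knowledge, no polynomial-time algorithm was known for general unperturbed Gaussian mixtures.

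### New results

Normalize $f(0)=0$. Given a rational point $x$ and an integer $b$, the oracle returns any rational number within $2^{-b}$ of $f(x)$. Running time counts bit operations, **including the bits of every query and answer**. To produce a continuous output, a sampler may draw standard Gaussian or uniform variables. Throughout, $0<\varepsilon\le 1/2$, and the bounds $k,r,B,D,\kappa\ge1$ are given.

**Theorem 1 (Gaussian mixtures).** *Let $\pi=\sum_{j\le k}w_jN(\mu_j,\Sigma_j)$ on $\mathbb R^d$, with $|\mu_j|\le D$ and $I\preceq\Sigma_j\preceq\kappa I$. In time $\mathrm{poly}(d,k,D,\kappa,\log(1/\varepsilon))$ one can output, with probability at least $1-\varepsilon$, an explicit mixture of at most $k$ Gaussians within total variation distance $\varepsilon$ of $\pi$. In particular, $\pi$ can be sampled to error $2\varepsilon$ in this time.*

For the general result, let $K=[-1,1]^d$ and suppose that
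$$
e^{-f(x)}=\sum_{j\le k} c_je^{-V_j(x)},\qquad \deg V_j\le r,\qquad \sup_K|V_j|\le B. \tag{1}
$$
Here the $V_j$ are real polynomials with $V_j(0)=0$, and the $c_j>0$ sum to $1$. These normalizations lose no generality.

**Theorem 2 (demixing).** *Under (1), in time $\mathrm{poly}(d,k,r,B,\log(1/\varepsilon))$ one can output at most $k$ weights $\hat c_l>0$ and procedures $U_l$. Each procedure uses the oracle and runs in time polynomial in the same parameters and the length of its input. With probability at least $1-\varepsilon$, there are indices $j(l)$ such that, for all rational $x\in K$,*
$$
|U_l(x)-V_{j(l)}(x)|\le\varepsilon,\qquad \Big|\sum_l\hat c_le^{-U_l(x)}-e^{-f(x)}\Big|\le\varepsilon e^{-f(x)}.
$$

The time is polynomial in $r$, although each $V_j$ may have exponentially many coefficients.

**Theorem 3 (log-concave components of different shapes).** *If the $V_j$ in (1) are convex on $K$, then the density proportional to $e^{-f}\mathbf 1_K$ can be sampled to total variation error $\varepsilon$ in time $\mathrm{poly}(d,k,r,B,\log(1/\varepsilon))$.*

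The next theorem adapts the hidden-mode construction of [1]. It shows that high precision is necessary, and that "polynomial" cannot be replaced by "smooth".

**Theorem 4 (limits).** *Sampling to total variation error $1/4$ requires at least $e^{d/8}/6-1$ queries in each of these cases.*

*(a) The target is $\frac12N(0,4I)+\frac12N(\mu,I)$ with unknown $\mu$ of norm $D\ge3\sqrt d$, and every query has $b\le D^2/4$.*

*(b) The dimension is large, $e^{-f}\propto e^{-V_1}+e^{-V_2}$, the $V_j$ are $C^\infty$ with $I/5\preceq\nabla^2V_j\preceq I$ and minimizers of norm at most $3\sqrt d$, and the oracle returns $f$ and all its derivatives exactly.*

Thus, for Gaussians, the unequal-covariance barrier is a barrier of precision. Part (a) also shows that polylogarithmic dependence on $D$ is impossible in Theorem 1.

Our exponents are large, and we make no claim of practicality. The results of [1, 3] also cover translates of non-polynomial potentials, which ours do not.

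### Method

We restrict the mixture to a curve and obtain $G(t)=\sum_j c_je^{q_j(t)}$. Linear programming finds a differential operator $L$ with $LG\approx0$. The main work is to show that $L$ nearly annihilates each component (Section 3), and to recover the components from $L$ (Section 4). Both steps must lose only polynomially many bits, even when components nearly coincide at many different scales.

Annihilating operators go back to Prony and are used for moment inversion in [8]. Liu and Moitra [9] isolate Gaussian components with differential operators for fixed $k$. Annihilators also appear in exact reconstruction of sums of powers [10], and Wronskian factorizations in counting zeros of exponential sums [11]. Matching answers through a common reference point follows black-box factorization and local list decoding [12, 13].

## 2. Preliminaries

For a power series $g=\sum g_it^i$, put $\|g\|_\rho=\sum|g_i|\rho^i$ and $\|g\|=\|g\|_1$. These norms are submultiplicative, and $\|g^{(i)}\|\le i!\,\|g\|_2$. Let $\mathcal P$ be the space of real polynomials of degree at most $r$ with zero constant term. On $\mathcal P$ we have $\|g\|\le\|g'\|\le r\|g\|$. We write $\mathcal W$ for the 1-Wasserstein distance.

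In Sections 2–5, **$C$ denotes a quantity $2^{\mathrm{poly}(k,r)}$** that may change from line to line. It depends only on $k$ and $r$. Subscripted versions are fixed quantities of this kind. The algorithms use explicit upper bounds for them, which can be read off from the proofs.

A point is *$\alpha$-far* from a family of nonzero polynomials if it has distance at least $\alpha$ from all their complex roots. If there are $n$ roots in total, the real points that are not $\alpha$-far have measure at most $2\alpha n$.

**Lemma 5.** *Let $p\ne0$ have degree at most $n$, and let $T\ge1$ and $0<\alpha\le1$. If $|t|\le T$ and $t$ is $\alpha T$-far from $p$, then*
$$(\alpha/3)^n\|p\|\le|p(t)|\le T^n\|p\|.$$

*Proof.* Each root $z$ satisfies $1+|z|\le2T+|t-z|\le3|t-z|/\alpha$. Factor $p$ and use submultiplicativity. The upper bound is immediate. ∎

**Operators.** Put $m=k^2r$ and $\partial=d/dt$. An *operator* means a nonzero $L=\sum_{i=0}^kp_i(t)\partial^i$ with real polynomial coefficients of degree at most $m$. It is *bounded* if all coefficients of all $p_i$ lie in $[-1,1]$. For $g\in\mathcal P$, write
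$$
e^{-g}Le^{g}=\sum_{i=0}^kp_i^g\,\partial^i,\qquad P_g=p_0^g.
$$
Thus $L(e^g)=P_ge^g$ and $\deg p_i^g\le m+kr$.

The polynomial $Y_i(g)=e^{-g}(e^g)^{(i)}$ is a sum of at most $i!$ products of derivatives of $g$. The only product with $i$ factors is $(g')^i$, and the others have fewer. Hence, for $i\le k$, $N\ge1$ and $\|g\|\le N$,
$$
\|Y_i(g)\|\le CN^i,\qquad \|Y_i(g)-(g')^i\|\le CN^{i-1}. \tag{2}
$$
For bounded $L$, the map $g\mapsto P_g=\sum_i p_iY_i(g)$ is $C$-Lipschitz and bounded by $C$ on the unit ball of $\mathcal P$.

**Wronskians.** Let $\varphi_j=Q_je^{q_j}$ for $1\le j\le s$, with distinct $q_j\in\mathcal P$ and nonzero real polynomials $Q_j$ of degree at most $n$. For $A\subseteq[s]$, the Wronskian of $(\varphi_j)_{j\in A}$ has the form
$$
W_A=w_A\exp\Big(\sum_{j\in A}q_j\Big),\qquad \deg w_A\le n_1:=s(n+sr),
$$
with $W_\emptyset=1$. Jacobi's classical identity states that, for distinct $i,j\notin A$,
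$$W_AW_{A+i+j}=\pm(W_{A+i}W_{A+j}'-W_{A+i}'W_{A+j}).$$
Therefore
$$
\frac{W_AW_{A+i+j}}{W_{A+i}W_{A+j}}=\pm\Big(q_j'-q_i'+\frac{w_{A+j}'}{w_{A+j}}-\frac{w_{A+i}'}{w_{A+i}}\Big). \tag{3}
$$
The right side is a nonzero polynomial plus a function vanishing at infinity. By induction on $|A|$, no $w_A$ vanishes identically.

## 3. Separated groups cannot cancel

The next lemma makes no assumption about distances within either group.

**Lemma 6.** *Let $\varphi_j$ be as above, with $\|q_j\|\le1$. Let $S\subseteq[s]$ and $0<\gamma\le1/2$. Suppose $\|q_i-q_j\|\ge\gamma$ whenever $i\in S$ and $j\notin S$. Then, for $t\in[0,1/2]$ outside a set of measure at most $\gamma$, and for all real $\sigma_j$,*
$$
\Big|\sum_{j\in S}\sigma_j\varphi_j(t)\Big|\le\gamma^{-\mathrm{poly}(s,n,r)}\max_{0\le i<s}\Big|\sum_{j=1}^s\sigma_j\varphi_j^{(i)}(t)\Big|.
$$

*Proof.* Here "poly" means $\mathrm{poly}(s,n,r)$. We may assume $S=\{1,\dots,a\}$ with $0<a<s$.

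*Step 1: a polynomial inequality.* Let $u,v\ne0$ have degree at most $n_1$, and let $\deg h<r$ and $\|h\|\ge\gamma$. We claim that $y=huv+uv'-u'v$ satisfies
$$
\|y\|\ge\gamma^{\mathrm{poly}}\|u\|\|v\|. \tag{4}
$$
Put $n_2=2n_1+r$, $\alpha_0=1/(4n_2)$ and $T=4n_1(3/\alpha_0)^r/(\alpha_0\gamma)$. Choose $t\in[0,T]$ that is $\alpha_0T$-far from $huv$. By Lemma 5,
$$
|h(t)|\ge\gamma(\alpha_0/3)^r,\qquad \Big|\frac{v'}v(t)-\frac{u'}u(t)\Big|\le\frac{2n_1}{\alpha_0T}\le\frac{|h(t)|}2.
$$
Hence $T^{n_2}\|y\|\ge|y(t)|\ge\frac\gamma2(\alpha_0/3)^{n_2}\|u\|\|v\|$, which proves (4).

*Step 2: a determinant bound.* For $0\le i\le a$ and $0\le l\le s-a$, let $W_{i,l}$ and $w_{i,l}$ refer to the set $\{1,\dots,i\}\cup\{a+1,\dots,a+l\}$. Put $\alpha=\gamma/(2(s+1)^2n_1)$. Fix $t\in[0,1/2]$ that is $\alpha$-far from all $w_{i,l}$. This excludes measure at most $\gamma$. Telescoping gives
$$
\frac{W_{[s]}}{W_SW_{S^c}}=\prod_{i=1}^a\prod_{l=1}^{s-a}\frac{W_{i,l}W_{i-1,l-1}}{W_{i,l-1}W_{i-1,l}}.
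$$
By (3), each factor is $\pm y/(uv)$ as in Step 1, where
$$u=w_{i,l-1},\quad v=w_{i-1,l},\quad h=q_{a+l}'-q_i',\quad y=\pm w_{i,l}w_{i-1,l-1}.$$
So (4) and Lemma 5 give
$$
\Big|\frac{W_{[s]}}{W_SW_{S^c}}(t)\Big|\ge\gamma^{\mathrm{poly}}. \tag{5}
$$

*Step 3: derivative bounds.* Every $\varphi\in\operatorname{span}(\varphi_j)_{j\in S}$ satisfies the Frobenius factorization
$$
(\partial-u_a)\cdots(\partial-u_1)\varphi=0,\qquad u_i=q_i'+\frac{w_{i,0}'}{w_{i,0}}-\frac{w_{i-1,0}'}{w_{i-1,0}}.
$$
Indeed, by Jacobi's identity, the first $i$ factors send $\varphi$ to $W(\varphi_1,\dots,\varphi_i,\varphi)/W_{i,0}$.

On the disc of radius $\alpha/2$ about $t$, each $u_i$ is holomorphic and bounded by $r+4n_1/\alpha$. Differentiate the equation $l<s-a$ times and expand it. This expresses $\varphi^{(a+l)}(t)$ in terms of lower derivatives. By Cauchy's estimates, the coefficients are at most $\gamma^{-\mathrm{poly}}$. Induction on $l$ yields
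$$
\max_{i<s}|\varphi^{(i)}(t)|\le\gamma^{-\mathrm{poly}}\max_{i<a}|\varphi^{(i)}(t)|. \tag{6}
$$
The same argument applies to $S^c$, using $w_{0,l}$.

*Step 4: inversion.* Choose the basis of $\operatorname{span}(\varphi_j)_{j\in S}$ whose derivatives of orders below $a$ at $t$ form the identity matrix. Do the same for $S^c$, with orders below $s-a$. Consider the $s\times s$ Wronskian matrix of the combined basis at $t$. Its entries are at most $\gamma^{-\mathrm{poly}}$ by (6), and its determinant is the ratio in (5). By Cramer's rule, its inverse has entries at most $\gamma^{-\mathrm{poly}}$.

Apply this inverse to the derivative vector of $\sum_j\sigma_j\varphi_j$. The first coordinate of the result is $\sum_{j\in S}\sigma_j\varphi_j(t)$. ∎

For a finitely supported signed measure $\sigma$ on $\mathcal P$, put $G_\sigma=\int e^q\,d\sigma(q)$.

**Lemma 7.** *There is $E=\mathrm{poly}(k,r)$ with the following property. Let $\nu,\hat\nu$ be probability measures, each with at most $k$ atoms, on the unit ball of $\mathcal P$. Let $0<\gamma\le1/8$.*

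*(a) For every bounded operator $L$ and every atom $q$ of $\nu$,*
$$\nu(\{q\})\,\|P_q\|\le C\gamma+\gamma^{-E}\|LG_\nu\|.$$

*(b) $\mathcal W(\nu,\hat\nu)\le C\gamma+\gamma^{-E}\|G_\nu-G_{\hat\nu}\|$.*

*Proof.* Let $\sigma$ be $\nu$ or $\nu-\hat\nu$. Join two atoms when their distance is less than $\gamma$. Each connected component $S$ has diameter at most $2k\gamma$. We claim that, for $q\in S$ and bounded $L$,
$$
|\sigma(S)|\,\|P_q\|\le C\gamma+\gamma^{-\mathrm{poly}(k,r)}\|LG_\sigma\|. \tag{7}
$$
Assume $P_q\neq0$. Apply Lemma 6 to the nonzero functions $P_ge^g$, where $g$ ranges over the atoms. By Lemma 5, we can choose a nonexceptional $t\in[0,1/2]$ that also satisfies $|P_q(t)|\ge\|P_q\|/C$. By Cauchy's estimates, the first $2k$ derivatives of $LG_\sigma$ at $t$ are at most $C\|LG_\sigma\|$. Replacing each $P_g(t)e^{g(t)}$ with $g\in S$ by $P_q(t)e^{q(t)}$ changes the weighted sum over $S$ by at most $C\gamma$. This proves (7).

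Part (a) follows because $\nu(S)\ge\nu(\{q\})$.

For (b), take $L$ to be the identity, so that $P_q=1$. A 1-Lipschitz function $\psi$ with $\psi(0)=0$ satisfies $|\int\psi\,d\sigma|\le\sum_S|\sigma(S)|+4k\gamma$. Now apply (7) and Kantorovich duality. ∎

## 4. Finding the approximate solutions of an operator

Fix an operator $L$ with rational coefficients, not necessarily bounded. For $g\in\mathcal P$ and $N\ge1$, define
$$
M(g,N)=\sum_{i=0}^k\|p_i^g\|N^i>0.
$$
Call $q\in\mathcal P$ an *approximate solution* if $\|P_q\|\le M(q,1)/2$.

**Proposition 8.** *There is $C_*=2^{\mathrm{poly}(k,r)}$ with the following property. Given $L$ and $R\ge1$, one can compute at most $k$ polynomials in $\mathcal P$ such that every approximate solution of norm at most $R$ is within $C_*$ of one of them. The time is polynomial in $k$, $r$, $\log R$ and the bit length of $L$.*

The error $C_*$ is large, but it is independent of $L$ and $R$. Rescaling will make it small.

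Leibniz's rule gives $p_l^h=\sum_{i\ge l}\binom il p_i^gY_{i-l}(h-g)$. So (2) implies
$$
M(h,N)\le C\,M(g,N)\qquad\text{if }\|h-g\|\le N. \tag{8}
$$
An approximate solution $q$ has $\|p_0^q\|\le\sum_{i\ge1}\|p_i^q\|$. Therefore
$$
M(q,N')\le2(N'/N)\,M(q,N)\qquad\text{for }1\le N'\le N. \tag{9}
$$

The algorithm alternates between refining a list and pruning it. We begin with the pruning test.

**Lemma 9.** *There is $C_1$ with the following property. Say that $g$ passes at scale $N$ if $\|P_g\|\le M(g,N)/C_1$. If $N\ge C_1$, there are no $k+1$ passing polynomials with pairwise distances at least $2(k+1)N$.*

*Proof.* First consider any $g_0,\dots,g_k\in\mathcal P$ with pairwise distances at least $N$. Use the Wronskians of $\varphi_i=e^{g_i}$, indexed by integer intervals. Telescoping gives
$$
\det\big(Y_a(g_i)\big)_{0\le a,i\le k}=\prod_{i<l}\frac{W_{[i,l]}W_{[i+1,l-1]}}{W_{[i,l-1]}W_{[i+1,l]}}.
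$$
Let $t\in[0,1]$ be $\alpha$-far from all $w_{[i,l]}$ and all $g_l'-g_i'$, where $\alpha=1/\mathrm{poly}(k,r)$. In (3), the logarithmic derivatives are then at most $\mathrm{poly}(k,r)$. By Lemma 5, $|g_l'(t)-g_i'(t)|$ is within a factor $C$ of $\|g_l-g_i\|$, so this term dominates once $C_1$ is large. Thus
$$
C^{-1}\le\frac{|\det(Y_a(g_i)(t))|}{\prod_{i<l}\|g_i-g_l\|}\le C. \tag{10}
$$

Now suppose that the pairwise distances are at least $2(k+1)N$. Relabel so that $i=0$ maximizes
$$\lambda_i=\frac{\|P_{g_i}\|}{\prod_{l\ne i}\|g_i-g_l\|}.$$
Let $h=g_0+\xi t$, with $\xi\in\{N,2N,\dots,(k+1)N\}$. For $l\ne0$,
$$
N\le\|h-g_0\|\le\|h-g_l\|\le2\|g_0-g_l\|. \tag{11}
$$

Choose one point of $[0,1]$ at which (10) holds for the original tuple and for each tuple obtained by replacing one $g_i$ by $h$. Require also that $|P_h|\ge\|P_h\|/C$ there. This is possible because only polynomially many roots must be avoided.

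At this point, use Cramer's rule to express $(Y_a(h))_a$ as a combination of the vectors $(Y_a(g_i))_a$. Take the inner product with $(p_a)_a$. By (10) and (11),
$$
\|P_h\|\le C\sum_i\lambda_i\prod_{l\ne i}\|h-g_l\|\le C\lambda_0\prod_{l\ne0}\|h-g_l\|\le C\|P_{g_0}\|.
$$
On the other hand, $P_h=\sum_ip_i^{g_0}\xi^i$ exactly. Interpolation at $\xi/N=1,\dots,k+1$ gives $M(g_0,N)\le C\|P_{g_0}\|$. This last $C$ does not depend on $C_1$. If $C_1$ exceeds it, then $g_0$ does not pass. ∎

Polynomials near an approximate solution $q$ do pass. Indeed, if $\|g-q\|\le N'$ and $1\le N'\le N$, then (8) and (9) give
$$\|P_g\|\le M(g,N')\le C(N'/N)\,M(g,N).$$
So there is $C_2\ge C_1$ such that
$$
N\ge C_2\ \text{ and }\ \|g-q\|\le N/C_2\quad\Longrightarrow\quad g\text{ passes at scale }N. \tag{12}
$$

**Lemma 10.** *For each $\theta=2^{-\mathrm{poly}(k,r)}$ there is $C_3$ with the following property. Given rational $g\in\mathcal P$ and $N\ge C_3$, one can compute in polynomial time a list of polynomials in $\mathcal P$ with integer coefficients, all within $2N$ of $g$. Every approximate solution $q$ with $\|q-g\|\le N$ is within $\theta N$ of a member of the list.*

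*Proof.* Define
$$
\Pi(t,\xi)=\frac{\sum_ip_i^g(t)N^i\xi^i}{M(g,N)},\qquad y=\frac{(q-g)'}N.
$$
The coefficients of $\Pi$ have $\ell^1$ norm $1$, and $\|y\|\le r$. Since $P_q=\sum_i p_i^gY_i(q-g)$, the estimates (2), (9) and (8) give
$$
\|\Pi(\cdot,y)\|\le\frac{\|P_q\|}{M(g,N)}+\frac CN\le\frac CN. \tag{13}
$$

Fix a rational $\beta\in(0,1)$, to be chosen below. The bivariate polynomial $\Pi(t,y(t)+\xi)$ has $\ell^1$ norm at least $(1+r)^{-k}$, because undoing the substitution increases the norm by a factor at most $(1+r)^k$. By interpolation in $\xi$, some $\xi_0\in(0,\beta]$ satisfies
$$\|\Pi(\cdot,y+\xi_0)\|\ge\beta^k/C.$$

Divide $[0,1]$ into $J$ equal cells, where $J$ is a sufficiently large polynomial in $k,r$. By Lemma 5, there is an explicit $\tau=\beta^k/C$ such that $|\Pi(t,y(t)+\xi_0)|>\tau$ whenever $t\in[0,1]$ is $1/J$-far from $\Pi(\cdot,y+\xi_0)$. Take $C_3$ large enough that the bound (13) is less than $\tau$. At these points, $\Psi=\Pi^2-\tau^2$ satisfies
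$$
\Psi(t,y(t))<0<\Psi(t,y(t)+\xi_0). \tag{14}
$$

Consider the leading coefficient and the discriminant, with respect to $\xi$, of the squarefree part of $\Psi$. They are nonzero polynomials in $t$ of degree at most $\mathrm{poly}(k,r)$, and this bound is independent of $J$ and $\tau$. So, for $J$ large enough, some cell contains none of their zeros and satisfies (14) throughout.

On this cell the distinct real roots of $\Psi(t,\cdot)$ are constant in number and, listed in increasing order, continuous in $t$. By (14), one of them lies in $(y(t),y(t)+\xi_0)$ for some $t$. It cannot cross either endpoint, so it lies in this interval on the whole cell.

The algorithm tries every cell and every root index up to $2k$. It computes that root to accuracy $\beta$ at $r$ equally spaced points of the cell, skipping the choice if the root is not defined. Real root isolation does this in polynomial time. It then interpolates a polynomial $\hat y$ of degree less than $r$. For the correct choice, $\|\hat y-y\|\le C\beta$.

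Choose $\beta=\theta/(2C)$, with this last $C$. Output $g+N\int_0^t\hat y$ with its coefficients rounded to integers, unless it is farther than $2N$ from $g$. For the correct choice, the distance to $q$ is at most $\theta N/2+r\le\theta N$. ∎

*Proof of Proposition 8.* We maintain a list of at most $k$ polynomials such that every approximate solution of norm at most $R$ is within $N$ of a member. Start with the list $\{0\}$ and $N=2^{\lceil\log_2R\rceil}$. Put $N_1=N/(8(k+1))$ and do the following.

1. Apply Lemma 10 to each member, with $\theta N=N_1/C_2$.
2. Keep the outputs that pass at scale $N_1$.
3. Keep a maximal subset of these with pairwise distances at least $N/4$.

By Lemma 9, at most $k$ polynomials remain. By (12), they cover the required solutions within $N_1/C_2+N/4\le N/2$. Halve $N$ and repeat.

All the steps are valid while $N$ exceeds a fixed $C_*$. There are $O(\log 2R)$ rounds. The listed polynomials have integer coefficients and norm $O(R)$, so bit lengths stay polynomial. ∎

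## 5. Recovery in one dimension

**Theorem 11.** *Let $\nu$ be a probability measure with at most $k$ atoms $q\in\mathcal P$, each with $\|q\|_9\le1$. Let $0<\eta\le1/2$. From approximate evaluations of $G=G_\nu$ on $[0,1]$, one can compute a probability measure $\hat\nu$ with at most $k$ atoms and $\mathcal W(\nu,\hat\nu)\le\eta$. The algorithm is deterministic and takes time $\mathrm{poly}(k,r,\log(1/\eta))$.*

*Proof.* By Lemma 7(b), there is $\eta_1=\eta^{\mathrm{poly}(k,r)}\le1/2$ such that it suffices to find $\hat\nu$ on the unit ball, with at most $k$ atoms and $\|G-G_{\hat\nu}\|\le13\eta_1$. Call an atom of $\nu$ *heavy* if its mass is at least $\eta_1/k$. Put $T=\lceil C_*/\eta_1\rceil$. We choose $\delta\le\eta_1$ in Step 3.

*Step 1: approximate $G$.* Interpolate at the nodes $0,1/n,\dots,1$. Since $|G|\le e$ on $|t|\le9$, Hermite's contour formula bounds the interpolation error on $|t|\le3$ by $O(2^{-n})$. Errors in the data are amplified by at most $(n+1)(4n)^n$. Also $\|g\|_2\le3\sup_{|t|=3}|g|$ for entire $g$. So $n=O(\log(1/\delta))$ evaluations, with $O(n\log n)$ bits each, give a rational polynomial $\hat G$ with $\|G-\hat G\|_2\le\delta$.

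*Step 2: find an operator.* Requiring $P_q=0$ at every atom imposes at most $k(m+kr+1)$ homogeneous linear equations on the $(k+1)(m+1)$ coefficients of $L$. Since $m=k^2r$, there is a nonzero solution. Scale it to be bounded, with one coefficient equal to $1$. It then satisfies $\|L\hat G\|\le C\delta$.

For each possible position of the coefficient $1$, minimize $\|L\hat G\|$ over bounded operators. Each of these problems is a linear program. The best solution is a bounded rational operator $L$ with
$$
M(0,1)\ge1,\qquad\|LG\|\le C\delta.
$$

*Step 3: locate the heavy atoms.* By (8), every atom satisfies $M(q,1)\ge1/C$. By Lemma 7(a), every heavy atom satisfies
$$
\|P_q\|\le(k/\eta_1)\,(C\gamma+C\gamma^{-E}\delta).
$$
Choose first $\gamma$ and then $\delta$, both of the form $\eta^{\mathrm{poly}(k,r)}$, so that
$$
\|P_q\|\le\tfrac12T^{-(m+kr+k)}M(q,1). \tag{15}
$$

Let $L_T=\sum_ip_i(Tt)T^{-i}\partial^i$. Its conjugate by $e^{q(Tt)}$ has coefficients $p_i^q(Tt)T^{-i}$. The zeroth coefficient has norm at most $T^{m+kr}\|P_q\|$, and the norms sum to at least $T^{-k}M(q,1)$. By (15), $q(Tt)$ is an approximate solution of $L_T$.

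Apply Proposition 8 to $L_T$ with $R=T^r$, and substitute $t/T$ for $t$ in its outputs. Elements of $\mathcal P$ have no constant term, so this shrinks distances by a factor at least $T$. We obtain at most $k$ polynomials $g_l$ that cover the heavy atoms within $\eta_1$. Discard those of norm greater than $1$. The cover survives, because the atoms have norm at most $1/9$.

*Step 4: fit the weights.* Moving every atom to its nearest $g_l$ changes $G$ by at most $e\eta_1+2e\eta_1\le9\eta_1$. Approximate each $e^{g_l}$ within $\eta_1$ by a rational polynomial $\hat G_l$. Minimize $\|\hat G-\sum_l\hat c_l\hat G_l\|$ over probability vectors $\hat c$, again by linear programming. The minimum is at most $11\eta_1$. Hence $\hat\nu=\sum_l\hat c_l\delta_{g_l}$ satisfies $\|G-G_{\hat\nu}\|\le13\eta_1$. ∎

This also gives a polynomial-time version of Pearson's method of moments with unequal variances.

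**Corollary 12.** *Let $X\sim\sum_{j\le k}w_jN(\mu_j,\sigma_j^2)$ with $|\mu_j|,\sigma_j\le1$. From its first $\mathrm{poly}(k,\log(1/\eta))$ moments, each given to that many bits, one can recover $\sum_j w_j\delta_{(\mu_j,\sigma_j^2)}$ to Wasserstein error $\eta$ in time $\mathrm{poly}(k,\log(1/\eta))$.*

*Proof.* Apply Theorem 11 to $G(t)=\mathbb Ee^{tX/18}$, whose exponents are $\mu_jt/18+\sigma_j^2t^2/648$. In Step 1, use the truncated Taylor series of $G$. ∎

## 6. Proof of Theorem 2

Merge equal potentials, so that the $V_j$ are distinct.

**A reference point.** Let $H=\lceil k^2dr/\varepsilon\rceil$, and choose $z$ uniformly from $\{1/H,2/H,\dots,1\}^d$. Put $\theta=(6H)^{-rd}(r+1)^{-d}$. We claim that, with probability at least $1-\varepsilon$,
$$
|V_i(z)-V_j(z)|\ge\theta\sup_K|V_i-V_j|\qquad\text{for all }i,j. \tag{16}
$$

Fix $i\ne j$ and a monomial of $V_i-V_j$ with largest absolute coefficient. Substitute $z_1,z_2,\dots$ in turn, and follow the coefficient of the remaining part of this monomial. Each step evaluates a univariate polynomial of degree at most $r$, one of whose coefficients is the previous value. The next coordinate is $1/(2H)$-far from this polynomial except with probability $r/H$. In that case, by Lemma 5, the value shrinks by a factor at most $(6H)^r$. There are at most $(r+1)^d$ monomials, so a union bound gives (16). Assume (16) from now on.

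**Restriction to a curve.** For rational $x\in K$, let
$$
\Gamma_x(t)=\tfrac t2(z-x)+\tfrac{t^2}2(z+x).
$$
This curve maps $[-1,1]$ into $K$. It passes through $x,0,z$ at $t=-1,0,1$. Lemma 5, with $\alpha=1/(4r)$, gives $\|V_j\circ\Gamma_x\|\le B(12r)^{2r}$. Put $\Lambda=9\lceil B\rceil(12r)^{2r}$. Then Theorem 11, with degree $2r$, applies to
$$
e^{-f(\Gamma_x(t/\Lambda))}=\sum_jc_je^{q_j(t)},\qquad q_j(t)=-V_j(\Gamma_x(t/\Lambda)).
$$

The map $q\mapsto(-q(\Lambda),-q(-\Lambda))$ is $\Lambda^{2r}$-Lipschitz into $(\mathbb R^2,\ell^\infty)$. So, for any $\eta>0$, we can compute a probability measure $\hat\rho_x$ with at most $k$ atoms such that
$$
\mathcal W(\hat\rho_x,\rho_x)\le\eta,\qquad\rho_x=\sum_jc_j\delta_{(V_j(z),V_j(x))}.
$$
The time is polynomial in $d,k,r,\log B,\log(1/\eta)$ and the length of $x$. Choose dyadic $\tau$ and $\eta$, within a factor two of the largest values allowed by
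$$
\tau\le\frac{\varepsilon e^{-2B}}{8k},\qquad\eta':=\frac{5k^3\eta}{\tau\theta}\le\frac{\varepsilon e^{-2B}}8.
$$
Then $\log(1/\eta)$ is polynomial in the parameters of the theorem.

**Matching.** We use the following consequence of an optimal coupling. If two measures with at most $k$ atoms are within $\eta$, then an atom of mass at least $p$ in one is within $k\eta/p$ of an atom of mass at least $p/k$ in the other.

Compute $\hat\rho_0$. Write $\hat c_l$ for the masses of its atoms and $a_l$ for their first coordinates. Retain the indices with $\hat c_l\ge\tau$. For each of them there is $j(l)$ with
$$
c_{j(l)}\ge\tau/k,\qquad|a_l-V_{j(l)}(z)|\le k\eta/\tau.
$$

To evaluate $U_l(x)$, compute $\hat\rho_x$. Among its atoms $(a,v)$ of mass at least $\tau/k^2$, choose one that minimizes $|a-a_l|$, and return $v$.

Some eligible atom is within $k^2\eta/\tau$ of $(V_{j(l)}(z),V_{j(l)}(x))$. So the chosen atom has $|a-a_l|\le2k^2\eta/\tau$. It is also within $k^3\eta/\tau$ of some $(V_i(z),V_i(x))$. Hence $|V_i(z)-V_{j(l)}(z)|\le4k^3\eta/\tau$, and (16) gives
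$$
|U_l(x)-V_{j(l)}(x)|\le\eta'\le\varepsilon.
$$

**The sum.** By (16), the map $V_j(z)\mapsto e^{-V_j(x)}$ extends to an $(e^B/\theta)$-Lipschitz function $\psi:\mathbb R\to[0,e^B]$. Therefore $\sum_l\hat c_l\psi(a_l)$, taken over all atoms, is within $e^B\eta'$ of $e^{-f(x)}$.

Dropping the unretained indices costs at most $k\tau e^B$. Replacing $\psi(a_l)$ first by $e^{-V_{j(l)}(x)}$ and then by $e^{-U_l(x)}$ costs at most $3e^B\eta'$. The total error is at most
$$e^B(k\tau+4\eta')\le\varepsilon e^{-B}\le\varepsilon e^{-f(x)}.\qquad∎$$

## 7. Sampling

### Proof of Theorem 1

Put $\varepsilon_1=\varepsilon/10$ and $R=\big\lceil D+1+\sqrt{4\kappa\log(2d/\varepsilon_1)}\,\big\rceil$. A Gaussian with mean of norm at most $D+1$ and covariance at most $2\kappa I$ has mass at least $1-\varepsilon_1$ in $[-R,R]^d$.

On this cube, the potentials
$$V_j(x)=\tfrac12x^\top\Sigma_j^{-1}x-\mu_j^\top\Sigma_j^{-1}x$$
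are bounded by $2dR^2$. Rescale the cube and apply Theorem 2 with accuracy $\varepsilon_0$. In the original coordinates, interpolate each $U_l$ at the points $0$, $\pm e_a$ and $e_a+e_b$ ($a<b$) by a quadratic $\tilde V_l$. Its coefficients are within $O(\varepsilon_0)$ of those of $V_{j(l)}$.

For a suitable $\varepsilon_0=\varepsilon/\mathrm{poly}(d,R,\kappa)$, it follows that:

- each $e^{-\tilde V_l}$ is proportional to a Gaussian with mean of norm at most $D+1$ and covariance at most $2\kappa I$;
- $\tilde F=\sum_l\hat c_le^{-\tilde V_l}$ is within a factor $e^{\pm\varepsilon_1}$ of $e^{-f}$ on the cube.

Normalize $\tilde F$ using the Gaussian integral formula. The resulting mixture and $\pi$ each have mass at most $\varepsilon_1$ outside the cube. Their conditional laws on the cube differ by at most $2\varepsilon_1$. So their distance is at most $4\varepsilon_1$, which leaves room to round the weights. ∎

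### Proof of Theorem 3

We use polynomial-time log-concave integration, due to Applegate and Kannan [14]. Let $V$ be convex and $\lambda$-Lipschitz on a box in $K$. Then the integral of $e^{-V}$ over the box can be estimated to relative error $\xi$, with failure probability $\delta$, in time $\mathrm{poly}(d,\lambda,1/\xi,\log(1/\delta))$. The algorithm uses values of $V$ to polynomially many bits.

By Markov's polynomial inequality, every partial derivative of every $V_j$ is at most $r^2B$ in absolute value on $K$. The same holds for $f$, whose gradient is a convex combination of the $\nabla V_j$. Apply Theorem 2 with polynomially many bits of accuracy. Integrating the components separately, we can then estimate $\int e^{-f}$ over any dyadic box to inverse-polynomial relative error.

To obtain logarithmic dependence on $1/\varepsilon$, we use the rejection method of Jerrum, Valiant and Vazirani [15]. Bisect $K$ cyclically along the coordinates to depth $n=d\lceil\log_2(2dr^2B)\rceil$. Then $f$ varies by at most $1$ on each leaf.

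Descend the tree, choosing each child in proportion to an estimate of its integral that is accurate to a factor $e^{\pm1/n}$. Draw $x$ uniformly from the leaf reached. Given the estimates, the proposal density $g(x)$ is known, and it is within a factor $e^{\pm3}$ of the target density. With $\hat Z$ the estimate at the root, accept with probability
$$
\frac{e^{-f(x)}}{e^4\hat Zg(x)}\in[e^{-8},1].
$$

An accepted point has the target law. Among $O(\log(1/\varepsilon))$ trials, one is accepted except with probability $\varepsilon/4$. Only polynomially many estimates are used. So failed estimates, failure of Theorem 2, and rounding of the acceptance probabilities can each be made to contribute at most $\varepsilon/4$, at polylogarithmic cost in $1/\varepsilon$. ∎

## 8. Proof of Theorem 4

Let $u$ be a uniformly random unit vector, and let $D\ge3\sqrt d$. Define
$$
\mathcal C_u=\{x:\langle x,u\rangle>|x|/2\},\qquad\ell(x)=d\log2+\frac{|x|^2}8-\frac{|x-Du|^2}2.
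$$
Outside the cone $\mathcal C_u$,
$$
\ell(x)\le d\log2-\tfrac38|x|^2+\tfrac D2|x|-\tfrac{D^2}2\le d\log2-\tfrac{D^2}3<-\tfrac{D^2}4. \tag{17}
$$

For (a), take $\mu=Du$. The density is proportional to $e^{-|x|^2/8}(1+e^{\ell(x)})$. By (17), the value $|x|^2/8$ is a valid oracle answer outside $\mathcal C_u$ whenever $b\le D^2/4$.

For (b), take $D=3\sqrt d$. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
$$
V_1=\frac{|x|^2}8-\log\big(1-e^{\ell}\chi(\ell+D^2/4)\big),\qquad V_2=\frac{|x|^2}8-\ell.
$$
We have $\nabla^2\ell=-\frac34I$, $|\nabla\ell|^2=\frac32(\max\ell-\ell)$ and $\max\ell=O(D^2)$. The logarithmic term is supported on $\{\ell\le1-D^2/4\}$, so its Hessian is $O(D^2e^{-D^2/4})$. Thus the Hessian bounds hold for large $d$, and the minimizers are $0$ and $Du$. By (17), $e^{-V_1}+e^{-V_2}=e^{-|x|^2/8}$ on a neighbourhood of the complement of $\mathcal C_u$.

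In both cases, the component $N(Du,I)$ has weight at least $1/2$. The cone contains the open ball of radius $\sqrt3D/2$ about $Du$. By Markov's inequality, the target gives the cone mass at least $\frac12(1-\frac4{27})=\frac{23}{54}$.

Run an algorithm that makes at most $Q$ queries on the function $|x|^2/8$. Its queries and output are independent of $u$. By the standard spherical cap bound, each lies in $\mathcal C_u$ with probability at most $e^{-d/8}$. If none does, the run on the actual target is identical, and its output is outside the cone. Error at most $1/4$ therefore forces
$$(Q+1)e^{-d/8}\ge\tfrac{23}{54}-\tfrac14>\tfrac16.\qquad∎$$

## References

1. R. Ge, H. Lee, A. Risteski. *Simulated tempering Langevin Monte Carlo II: An improved proof using soft Markov chain decomposition.* arXiv:1812.00793.
2. J. Garg, K. Balasubramanian, Q. Zhou. *Restricted spectral gap decomposition for simulated tempering targeting mixture distributions.* arXiv:2505.15059.
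3. Q. Zhou. *Polynomial mixing times of simulated tempering for mixture targets by conductance decomposition.* arXiv:2511.00708.
4. D. Woodard, S. Schmidler, M. Huber. *Sufficient conditions for torpid mixing of parallel and simulated tempering.* Electron. J. Probab. 14 (2009).
5. *Sampling from multi-modal distributions with polynomial query complexity in fixed dimension via reverse diffusion.* arXiv:2501.00565.
6. *On theoretical guarantees and a blessing of dimensionality for nonconvex sampling.* arXiv:2411.07776.
7. *Markov chain Monte Carlo with diffusion paths.* arXiv:2607.11631.
8. D. Batenkov. *Moment inversion problem for piecewise D-finite functions.* Inverse Problems 25 (2009).
9. A. Liu, A. Moitra. *Settling the robust learnability of mixtures of Gaussians.* arXiv:2011.03622.
10. *PIT and reconstruction for sums of powers.* arXiv:2611.07106. See also arXiv:2602.20832.
11. *Estimating the number of real zeros of linear combinations of radicals of polynomials.* arXiv:2609.02871.
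12. E. Kaltofen, B. Trager. *Computing with polynomials given by black boxes for their evaluations.* J. Symbolic Comput. 9 (1990).
13. M. Sudan, L. Trevisan, S. Vadhan. *Pseudorandom generators without the XOR lemma.* J. Comput. System Sci. 62 (2001).
14. D. Applegate, R. Kannan. *Sampling and integration of near log-concave functions.* STOC 1991.
15. M. Jerrum, L. Valiant, V. Vazirani. *Random generation of combinatorial structures from a uniform distribution.* Theoret. Comput. Sci. 43 (1986).
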